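# WORD MAPS ON CLASSICAL GROUPS

Claude

*Autonomous unpublished manuscript*

### Surjectivity in Types B, C and D

**Abstract.** Every nontrivial word is shown to be surjective on the compact groups Sp(n), SO(2n) and SO(2n+1), and on all groups isogenous to them, whenever n is divisible by a certain power of two depending only on the word. This settles the weak form of Larsen's conjecture in types B, C and D, with no restriction on the word. Arbitrary ranks are also considered, and it is shown that for Sp(n) and SO(2n) a divisibility hypothesis cannot be avoided.

## 1. Introduction.

Let $F$ be the free group on $x_1,\dots,x_r$ and fix $w\ne 1$ in $F$. For a group $K$ we write $w(K)$ for the set of values of $w$ on $K^r$, and we call $w$ *surjective on* $K$ if $w(K)=K$.

On a fixed $SU(n)$ the set $w(K)$ can lie in an arbitrarily small neighborhood of the identity [14]. Larsen conjectured in 2008 that a fixed word is nevertheless surjective on compact connected simple Lie groups of large rank (see [2], [10], [13]). The *weak form* of the conjecture, as it is called in [13] for $SU(n)$, asks for surjectivity in infinitely many ranks.

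Gotô [6] treated the commutator. Elkasapy and Thom [2] extended his method to all two-variable words outside the second derived subgroup $F''$. They obtained surjectivity on $SU(n)$ when $n$ has no small prime factor, and noted that the method adapts to other compact groups but cannot reach $F''$. For arbitrary words, Hui, Larsen and Shalev [7] proved that $w(K)^2=K$ in large rank. Schneider and Thom [13] proved that $w(U(n))$ is asymptotically dense in the normalized rank metric, and left exact surjectivity open. For a general word in $F''$ we know of no earlier result which provides even one compact simple Lie group on which it is surjective.

Our main result (Corollary 1.3) proves the weak form for all words in types $B$, $C$ and $D$. It makes no assertion of surjectivity in type $A$.

The argument has parallels in Exel's work on the soft torus [3]. There a pair of unitaries is unwound into a chain indexed by $\mathbf Z$ (Section 2). A degenerate position is escaped by inserting a parameter and showing that a determinant, analytic in that parameter, does not vanish identically (Proposition 3.2). Finally, closed chains are constrained by the fact that commutators have determinant one (Theorem 5.1). Analogues of the first two steps appear below for an arbitrary word. We shall avoid the constraint by closing the chain with a change of sign.

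Recall from [4] that the Fox derivatives $\partial_i:F\to\mathbf Z[F]$ are determined by
$$\partial_i x_j=\delta_{ij},\qquad \partial_i(gh)=\partial_i g+g\,\partial_i h.$$
Representations will always be extended linearly to group rings. The following criterion is Gotô's argument, in essentially the form used in [2] and [13].

**1.1 Proposition.** *Let $K$ be a compact connected Lie group with maximal torus $T$, and let the Weyl group $W$ act on the Lie algebra $\mathfrak t$ of $T$. Suppose that $\sigma:F\to W$ is a homomorphism such that $\sigma(w)=1$ and $\sigma(\partial_i w)$ is invertible on $\mathfrak t$ for some $i$. Then $w(K)=K$.*

**Proof.** Choose a homomorphism $\rho$ from $F$ to the normalizer of $T$ which lifts $\sigma$. For $h\in\mathfrak t$ define a homomorphism $\rho_h$ by
$$\rho_h(x_i)=\exp(h)\rho(x_i),\qquad \rho_h(x_j)=\rho(x_j)\quad (j\ne i).$$
Then
$$\rho_h(g)=\exp\big(\sigma(\partial_i g)h\big)\,\rho(g)\qquad\text{for all } g\in F.$$
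Indeed, this holds for the generators, and the product rule shows that the elements for which it holds form a subgroup.

Since $\sigma(w)=1$ we have $\rho(w)\in T$. Hence $\rho_h(w)$ runs through all of $T$ as $h$ runs through $\mathfrak t$. Every element of $K$ is conjugate into $T$, and $w(K)$ is invariant under conjugation. ∎

Let $W_n$ be the group of $n\times n$ signed permutation matrices. Let $W_n^+$ be the subgroup of those with an even number of entries equal to $-1$. Acting on $\mathfrak t=\mathbf R^n$, the first is the Weyl group of $B_n$ and $C_n$, and the second is the Weyl group of $D_n$.

The next two sections are devoted to the following fact.

**1.2 Theorem.** *There exist a power of two $M=M(w)$, an index $i$ and a homomorphism $\sigma:F\to W_M^+$ such that $\sigma(w)=1$ and $\det\sigma(\partial_i w)\ne0$.*

Applying (1.1) to the direct sum of $n/M$ copies of $\sigma$, we obtain

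**1.3 Corollary.** *If $M$ divides $n$, then $w$ is surjective on every compact connected semisimple Lie group with root system $B_n$, $C_n$ or $D_n$. This includes $Sp(n)$, $SO(2n)$, $SO(2n+1)$, the corresponding spin groups, and their quotients by central subgroups.*

## 2. An Infinite Chain.

In this section we find an action of $F$ on finitely many copies of $\mathbf Z$ in which $w$ acts trivially, but one of its Fox derivatives has nonzero determinant.

Let $R$ be the normal closure of $w$ in $F$, and put $H_0=F$. Suppose that $H_j$ has been defined and is a normal subgroup of finite index containing $R$. Let $A_j$ be the group of homomorphisms $H_j\to\mathbf Z$ which vanish on $R$, and put
$$H_{j+1}=\{h\in H_j:\ \varphi(h)\text{ is even for every }\varphi\in A_j\}.$$
This subgroup contains $R$. It is normal in $F$, because conjugation by $F$ preserves $A_j$. The quotient $H_j/H_{j+1}$ is finitely generated, abelian and of exponent at most two. So every $H_j$ has index a power of two in $F$. Put
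$$H_\infty=\bigcap_j H_j,\qquad Q=F/H_\infty,\qquad Q_j=H_j/H_\infty.$$

Towers of this kind were introduced by Agol [1], and their mod $p$ version is studied in [11]. We need no residual property of $F/R$. The next lemma shows that $Q$ always retains enough of it.

**2.1 Lemma.**

*(i) Every $\varphi\in A_j$ vanishes on $H_\infty$. Hence $A_j=\operatorname{Hom}(Q_j,\mathbf Z)$.*

*(ii) For some $i$, the image of $\partial_i w$ in $\mathbf Z[Q]$ is nonzero.*

**Proof.** (i) Suppose that $\varphi(H_{j+k})\subseteq 2^k\mathbf Z$. Then the restriction of $2^{-k}\varphi$ to $H_{j+k}$ belongs to $A_{j+k}$, so $\varphi(H_{j+k+1})\subseteq 2^{k+1}\mathbf Z$. By induction these inclusions hold for all $k$, and so $\varphi(H_\infty)=0$. The last assertion follows because $R\subseteq H_\infty$.

(ii) Suppose that all the images are zero. Then every $\partial_i w$ vanishes in $\mathbf Z[F/H_j]$, for every $j$.

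The word $w$ spells a loop in the Cayley graph of $F/H_j$, whose fundamental group is $H_j$. The coefficients of $\partial_i w$ in $\mathbf Z[F/H_j]$ count, with signs, the passages of this loop through the edges labelled $x_i$. The loop is therefore homologous to zero, that is, $w\in[H_j,H_j]$.

As $[H_j,H_j]$ is normal in $F$, it contains $R$. Thus $A_j=\operatorname{Hom}(H_j,\mathbf Z)$, and since $H_j$ is free,
$$H_{j+1}=[H_j,H_j]\,H_j^2\qquad\text{for all } j.$$
In a finite 2-group the series defined by this recursion reaches the trivial subgroup. So every homomorphism from $F$ to a finite 2-group kills some $H_j$. Free groups are residually finite 2-groups [12], whence $H_\infty=1$. This is impossible, since $1\ne w\in H_\infty$. ∎

Fix an integer $l\ge0$ and a basis $\varphi_1,\dots,\varphi_b$ of $\operatorname{Hom}(Q_l,\mathbf Z)$. Let $X$ be the group of characters of $Q_l$ of the form
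$$\chi(q)=z_1^{\varphi_1(q)}\cdots z_b^{\varphi_b(q)},\qquad z_1,\dots,z_b\in\mathbf C^\times .$$
For $0\le j\le l$ let $\pi_{j,\chi}$ be the representation of $Q_j$ induced from $\chi$. For $a\in\mathbf C[Q_j]$ put
$$D_j(a)(\chi)=\det\pi_{j,\chi}(a).$$
This is a Laurent polynomial in $z_1,\dots,z_b$. We call $a$ *separated* if distinct elements of its support lie in distinct cosets of $Q_l$.

The proof of the next proposition extracts leading terms along the tower. It is an elementary, finite dimensional version of the idea behind Kielak's use of Novikov rings in [9]; see also [8].

**2.2 Proposition.** *If $0\le j\le l$ and $a\in\mathbf C[Q_j]$ is nonzero and separated, then $D_j(a)$ is not identically zero.*

**Proof.** We use descending induction on $j$. If $j=l$, then $a$ is a nonzero multiple of a single group element and the assertion is clear.

Let $j<l$, and let $L$ be the intersection of the kernels of all homomorphisms $Q_j\to\mathbf Z$. By (2.1.i) we have $L\subseteq Q_{j+1}$. The group $Q_j/L$ is free abelian of finite rank. We may therefore choose $\psi:Q_j\to\mathbf Z$ which takes distinct values on any two elements of the support of $a$ that are distinct modulo $L$.

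Write $a=\sum_q a_q q$. The terms on which $\psi$ is largest lie in one coset of $L$. Their sum thus has the form $ge$, where $g\in Q_j$ and
$$e\in\mathbf C[L]\subseteq\mathbf C[Q_{j+1}]$$
is nonzero and separated.

We first show that $D_j(e)\ne0$. The representation $\pi_{j,\chi}$ is induced from $\pi_{j+1,\chi}$, and $Q_{j+1}$ is normal in $Q_j$. Its restriction to $Q_{j+1}$ is therefore the direct sum of the representations $q\mapsto\pi_{j+1,\chi}(c^{-1}qc)$, where $c$ runs through a set of coset representatives. Hence
$$D_j(e)=\prod_c D_{j+1}(c^{-1}ec).$$
Each $c^{-1}ec$ is separated, because $Q_l$ is normal in $Q$. By induction each factor is a nonzero Laurent polynomial, and so is the product. Fix $\chi\in X$ with $D_j(e)(\chi)\ne0$.

Now we insert a parameter. For $s\in\mathbf C^\times$ let $\chi_s(q)=s^{\psi(q)}\chi(q)$, for $q\in Q_l$. Then $\chi_s\in X$. Since $\psi$ is defined on all of $Q_j$, the representation $\pi_{j,\chi_s}$ is equivalent to $q\mapsto s^{\psi(q)}\pi_{j,\chi}(q)$. Therefore
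$$f(s):=D_j(a)(\chi_s)=\det\Big(\sum_q a_q\,s^{\psi(q)}\,\pi_{j,\chi}(q)\Big).$$
The coefficient of $s^{\psi(g)[Q_j:Q_l]}$ in this Laurent polynomial is
$$\det\pi_{j,\chi}(ge)=\det\pi_{j,\chi}(g)\cdot D_j(e)(\chi)\ne0 .$$
So $f$ does not vanish identically, and neither does $D_j(a)$. ∎

**2.3 Theorem.** *There exist a power of two $m$, an index $i$ and a homomorphism*
$$\pi:F\longrightarrow GL_m(\mathbf Z[t,t^{-1}])$$
*with the following properties.*

*(i) Each $\pi(g)$ has exactly one nonzero entry in each row and column, and these entries are powers of $t$.*

*(ii) $\pi(w)=1$.*

*(iii) $\Delta(t)=\det\pi(\partial_i w)$ is a nonzero Laurent polynomial.*

**Proof.** By (2.1.ii) we can choose $i$ so that the image $a$ of $\partial_i w$ in $\mathbf Z[Q]$ is nonzero. Since $\bigcap_l Q_l=1$, the element $a$ is separated when $l$ is large. Fix such an $l$. By (2.2) we have $D_0(a)\ne0$.

Choose integers $k_1,\dots,k_b$ such that the substitution $z_\nu=t^{k_\nu}$ sends distinct monomials of $D_0(a)$ to distinct powers of $t$. Put $\varphi=\sum_\nu k_\nu\varphi_\nu$. Let $\pi$ be the representation of $Q$ induced from the character $q\mapsto t^{\varphi(q)}$ of $Q_l$, regarded as a representation of $F$. Its size is $m=[F:H_l]$.

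In the basis given by coset representatives, (i) holds. Property (ii) holds because $w$ is trivial in $Q$, and (iii) holds by the choice of the $k_\nu$. ∎

If $t$ is read as the bilateral shift, $\pi$ becomes an action of $F$ on $\{1,\dots,m\}\times\mathbf Z$ which commutes with translation. This is our infinite chain.

## 3. Closing the Chain.

The obvious way to make the chain finite is to replace $t$ by a cyclic shift. For $w\in[F,F]$ this never satisfies (1.2). One obtains ordinary permutation matrices, and $\partial_i w$ multiplies the constant vector by the exponent sum of $x_i$ in $w$, which is zero. This is the infinitesimal form of the constraint that commutators have determinant one.

We close the chain with a sign instead. Let $J_N\in W_N$ be given on the standard basis by
$$J_Ne_k=e_{k+1}\quad(1\le k<N),\qquad J_Ne_N=-e_1 .$$
Substituting $J_N$ for $t$ in (2.3) gives a homomorphism
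$$\sigma_N:F\longrightarrow W_{mN},\qquad \sigma_N(w)=1.$$

**3.1 Lemma.** *One has $\det\sigma_N(\partial_i w)=\prod_{\zeta^N=-1}\Delta(\zeta)$.*

**Proof.** The characteristic polynomial of $J_N$ is $t^N+1$, which has simple roots. After diagonalizing $J_N$, the matrix $\sigma_N(\partial_i w)$ becomes the direct sum of the matrices $\pi(\partial_i w)|_{t=\zeta}$ over these roots. ∎

**Proof of Theorem 1.2.** Let $N$ be a power of two which exceeds the difference between the largest and the smallest exponent in $\Delta$. Then $t^N+1$ is a cyclotomic polynomial, and so is irreducible over $\mathbf Q$. Up to a power of $t$, $\Delta$ is a nonzero integer polynomial of degree less than $N$. The two therefore have no common root, and $\det\sigma_N(\partial_i w)\ne0$ by (3.1).

Put $\sigma=\sigma_N\oplus\sigma_N$ and $M=2mN$. Every $\sigma(g)$ has an even number of entries equal to $-1$, so $\sigma$ takes values in $W_M^+$. ∎

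The same homomorphism works for algebraic groups. For these types, Gordeev, Kunyavskiĭ and Plotkin [5] showed that regular semisimple elements are word values (in type $D$, for even rank). When $M$ divides the rank, regularity is not needed.

**3.2 Corollary.** *Let $G$ be a semisimple algebraic group with root system $B_n$, $C_n$ or $D_n$ over an algebraically closed field $k$. If $M$ divides $n$, every semisimple element of $G(k)$ lies in $w(G(k))$.*

**Proof.** Let $T$ be a maximal torus with cocharacter lattice $Y$, so that $T(k)=Y\otimes k^\times$. Let $\sigma'$ be the direct sum of $n/M$ copies of $\sigma$. Then $\sigma'(\partial_i w)$ acts on $Y$ with nonzero determinant. Since $k^\times$ is divisible, it induces a surjective endomorphism of $T(k)$.

The computation in (1.1), with an element of $T(k)$ in place of $\exp(h)$, now shows that $T(k)\subseteq w(G(k))$. Every semisimple element is conjugate into $T(k)$. ∎

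## 4. Arbitrary Rank.

Corollary (1.3) puts no condition on the eigenvalues, so it can be used on one block of a larger matrix. In any rank, then, fewer than $M$ coordinates of the maximal torus remain to be dealt with.

**4.1 Corollary.** *Every element of $Sp(n)$ becomes a value of $w$ after adding an identity block of size less than $M$. Every element of $SO(d)$ becomes one after adding an identity block of size less than $2M$. In particular, $w$ is surjective on $\bigcup_n Sp(n)$ and on $\bigcup_d SO(d)$.*

**Proof.** Round $n$ up to a multiple of $M$, round $d$ up to a multiple of $2M$, and apply (1.3). ∎

The identity block can be replaced by a block with small angles.

**4.2 Lemma.** *There is $\delta=\delta(w)>0$ such that every element of $SU(2)$ with eigenvalues $e^{\pm i\theta}$, $|\theta|\le\delta$, is a value of $w$.*

**Proof.** The set $w(SU(2))$ is connected, is invariant under conjugation, and contains $1$. It contains another element, because $SU(2)$ has free subgroups of every finite rank. The angles $\theta\in[0,\pi]$ of its elements therefore form a nondegenerate interval containing $0$. ∎

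An element of $Sp(n)$, $SO(2n)$ or $SO(2n+1)$ is conjugate to an element of the standard maximal torus. We call the coordinates $\theta_1,\dots,\theta_n\in[-\pi,\pi]$ of the latter its *angles*.

**4.3 Theorem.** *Let $K$ be $Sp(n)$ or $SO(2n+1)$ with $n$ arbitrary, or $SO(2n)$ with $n$ even. If at least $M$ of the angles of $g\in K$ lie in $[-\delta,\delta]$, then $g\in w(K)$.*

**Proof.** We may assume that $g$ lies in the standard torus. Write $n=qM+s$ with $0\le s<M$, and set aside $s$ angles in $[-\delta,\delta]$. By (1.3) the block formed by the other angles is a value of $w$ in $Sp(qM)$, or in $SO(2qM)$ in the orthogonal cases.

If $K=Sp(n)$, each remaining angle is obtained in its own copy of $Sp(1)=SU(2)$, by (4.2).

In the orthogonal cases we group the remaining angles in pairs. Under the covering $SU(2)\times SU(2)\to SO(4)$, a block with angles $\theta,\theta'$ is the image of a pair with angles $(\theta+\theta')/2$ and $(\theta-\theta')/2$. By (4.2) it is a value of $w$.

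Since $M$ is even, an unpaired angle $\theta$ is left only if $n$ is odd, and then $K=SO(2n+1)$. Together with the spare coordinate it forms a block in $SO(3)$. This block is the image of an element of $SU(2)$ with angle $\theta/2$, so it too is a value of $w$. Taking direct sums completes the proof. ∎

## 5. An Obstruction in Odd Rank.

One may ask whether the divisibility hypothesis in (1.3) is only a defect of the method. In types $C$ and $D$ it is not. As in Section 5 of [3], the reason is the rigidity of a pair of unitaries whose commutator is a scalar.

We write $[g,h]=ghg^{-1}h^{-1}$ and use the identity
$$\partial_i[g,h]=(1-ghg^{-1})\,\partial_i g+(g-[g,h])\,\partial_i h. \tag{$*$}$$

**5.1 Theorem.** *Let $w=[xy^2x^{-1},y]$. If $n$ is odd, then $-1$ is not a value of $w$ in $Sp(n)$ or in $SO(2n)$. If $n$ is even, then $w$ is surjective on $Sp(n)$.*

**Proof.** Both groups lie in $U(2n)$. Suppose that $w(u,v)=-1$ with $u,v\in U(2n)$, and put $a=uv^2u^{-1}$. Then $av=-va$. Writing $\mu_a$ and $\mu_v$ for eigenvalue multiplicities, it follows that
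$$\mu_a(\lambda)=\mu_a(-\lambda),\qquad \mu_v(\lambda)=\mu_v(-\lambda).$$
Since $a$ is conjugate to $v^2$,
$$\mu_a(\lambda^2)=\mu_v(\lambda)+\mu_v(-\lambda)=2\mu_v(\lambda).$$
So the eigenvalues of $a$ come in antipodal pairs, and the two members of each pair have the same even multiplicity. Hence $4$ divides $2n$.

For the last assertion define $\sigma:F\to W_2$ by $\sigma(x)=1$ and $\sigma(y)=J_2$. Then $\sigma(w)=1$, and $(*)$ gives
$$\sigma(\partial_x w)=(1-J_2)(1-J_2^2)=2(1-J_2),$$
which is invertible. Apply (1.1) to $n/2$ copies of $\sigma$. ∎

Thus, for $Sp(n)$ and $SO(2n)$, the integer $M$ in (1.3) cannot in general be taken odd, and surjectivity in infinitely many ranks cannot be improved to surjectivity in all large ranks.

The element missed in (5.1) is central, so the argument says nothing about the adjoint groups. We have not been able to decide the following.

**5.2 Question.** *Is every nontrivial word surjective on $Sp(n)/\{\pm1\}$, $SO(2n)/\{\pm1\}$ and $SO(2n+1)$ for all large $n$?*

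## 6. An Example.

The proof of (1.2) may produce a very large $M$, but for a given word a small $\sigma$ can sometimes be found directly. Consider
$$w=\big[[x,y],[x^2,y^2]\big]\in F'',$$
which is singled out in [2] as a first case beyond the method of that paper.

Let $\sigma(x)$ and $\sigma(y)$ be left multiplication by $\mathbf i$ and $\mathbf j$ on the quaternions. In the basis $1,\mathbf i,\mathbf j,\mathbf k$ these are signed permutation matrices, each with two entries equal to $-1$. So $\sigma$ takes values in $W_4^+$.

Put $c=[x,y]$ and $d=[x^2,y^2]$. Then $\sigma(c)=-1$ and $\sigma(d)=1$, so $\sigma(w)=1$. Two applications of $(*)$ give
$$\sigma(\partial_x d)=2(1+\mathbf i),\qquad \sigma(\partial_x w)=-2\,\sigma(\partial_x d)=-4(1+\mathbf i),$$
and the last of these is invertible.

By (1.1), this word is surjective on $Sp(n)$, $SO(2n)$ and $SO(2n+1)$ whenever $4$ divides $n$. The root systems $F_4$ and $E_8$ contain $D_4$ and $D_8$ respectively as subsystems of full rank, so the word is surjective on the compact groups of these two types as well.
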